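\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\def\Td{\operatorname{Td}}\def\ch{\operatorname{ch}}
\def\wTd{\widetilde{\Td}}\def\wch{\widetilde{\ch}}
\def\Str{\operatorname{Str}}\def\supp{\operatorname{supp}}
\def\ddb{\mathrm{i}\partial\bar\partial}
\def\PP{\mathbb{P}^1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\title[Virtual K\"ahler metrics]{The local index density and the analytic torsion of the Dolbeault complex without the K\"ahler condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local index density of the Dolbeault complex is the Todd form for a K\"ahler metric, but not for a general Hermitian metric. We show that every complex manifold carries a virtual K\"ahler metric: a finite signed sum of Hermitian metrics, of total weight one, in which the germs that are not K\"ahler cancel at every point. The corresponding sum of heat supertraces satisfies the local Riemann--Roch theorem, also after a Witten deformation. This is used to construct canonical analytic torsion forms for holomorphic families of arbitrary compact complex manifolds. They satisfy the transgression and anomaly formulas of Bismut and K\"ohler, and agree with their forms in the K\"ahler case. In degree zero they give a metric on the determinant of the cohomology for which the curvature theorem of Bismut, Gillet, and Soul\'e holds with no hypothesis on the fibers or on the metrics. The BCOV metric is thereby extended to non-K\"ahler manifolds with trivial canonical bundle. A by-product is a short elliptic proof of Bismut's Riemann--Roch--Grothendieck theorem in Bott--Chern cohomology.
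\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
\'Alvarez L\'opez and Gilkey~\cite{AG} proved that perturbing the de~Rham complex by a closed $1$-form leaves its local index density unchanged. They also pointed out two ways in which the Dolbeault complex is less rigid. First, the perturbing form does enter the density; for K\"ahler metrics they later found exactly how~\cite{AG2}. Second, by a result of Gilkey, Nik\v cevi\'c, and Pohjanpelto~\cite{GNP}, the K\"ahler hypothesis cannot be dropped from the local Riemann--Roch theorem of Patodi~\cite{P}. The present paper concerns the second difficulty.

It matters because the theory of holomorphic torsion, begun by Ray and Singer~\cite{RS} and by Quillen~\cite{Q}, rests on the local theorem. The curvature and anomaly formulas of Bismut, Gillet, and Soul\'e~\cite{BGS1,BGS2,BGS3}, and those of Bismut and K\"ohler~\cite{BK} for torsion forms, all require K\"ahler fibers. When a K\"ahler metric exists, the anomaly formula can serve as a definition for other Hermitian metrics; see Burgos Gil, Freixas i Montplet, and Li\c tcanu~\cite{BFL}. When none exists, there is no metric to start from.

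Bismut~\cite{B89} obtained a local index theorem for Hermitian metrics satisfying $\partial\bar\partial\omega=0$, but many manifolds have no such metric. He later proved the Riemann--Roch--Grothendieck theorem in Bott--Chern cohomology without any K\"ahler hypothesis~\cite{B13}, by passing to a hypoelliptic Laplacian on the total space of the tangent bundle. Bismut, Shen, and Wei~\cite{BSW} extended this to coherent sheaves. These theorems are identities between cohomology classes. They imply that the transgression equation for a torsion form has a solution, but they do not single one out.

We construct a canonical solution. It commutes with base change, satisfies the anomaly formula, and extends the one of Bismut and K\"ohler. To our knowledge, no construction with these properties was available for non-K\"ahler fibers, even in degree zero. We keep the usual elliptic operators and replace one metric by a signed sum of several. Two limitations should be noted. In positive degree we assume, as in~\cite{BK}, that the cohomology of the fibers has constant dimension. Also, we do not treat the immersion formula of Bismut and Lebeau~\cite{BL} or compositions of submersions.

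\subsection{Notational conventions}
A {\it fibration} is a proper holomorphic submersion $\pi:M\to S$ of complex manifolds. Its fibers $X=X_s$ have complex dimension $n\ge1$ and real dimension $m=2n$. We write $TX$ for the holomorphic vertical tangent bundle and $\pi_*$ for integration along the fibers. A real $(1,1)$-form $\omega$ on $M$ is {\it admissible} if it is positive on every fiber. It then defines a Hermitian metric $g_\omega$ on $TX$. We do not assume $d\omega=0$. Characteristic forms such as $\Td(g)$ and $\ch(h)$ are computed from Chern connections.

Set $dd^c:=\frac{\mathrm i}{2\pi}\partial\bar\partial$. Let $P^S$ be the space of sums of smooth forms of types $(p,p)$ on $S$. Let $\widetilde P^S$ be its quotient by the $C^\infty$ closure of $P^S\cap(\operatorname{im}\partial+\operatorname{im}\bar\partial)$. Taking the closure changes nothing if $S$ is compact, and the part of degree zero is always $C^\infty(S)$. For a form $\sigma$ on $S\times\PP$, put
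$$
I(\sigma):=-\int_{\PP}\log|z|^2\,\sigma\,.
$$
This vanishes if $\sigma$ is pulled back from $S$. The Poincar\'e--Lelong formula gives
\begin{equation}\label{E1.a}
\tau|_{z=\infty}-\tau|_{z=0}=I(dd^c\tau)\quad\text{in }\widetilde P^S\qquad\text{for }\tau\in\widetilde P^{S\times\PP}\,.
\end{equation}

Let $h$ and $h'$ be metrics on a holomorphic bundle. Choose a metric $\tilde h$ on its pull-back to the product with $\PP$ which equals $h$ at $z=0$ and $h'$ at $z=\infty$. The {\it Bott--Chern class} of a characteristic form $\Phi$ is $\widetilde\Phi(h,h'):=I(\Phi(\tilde h))$. By~\cite{BGS1}, it does not depend on $\tilde h$, and
$$
dd^c\widetilde\Phi(h,h')=\Phi(h')-\Phi(h),\qquad
\widetilde\Phi(h,h')+\widetilde\Phi(h',h'')=\widetilde\Phi(h,h'')\,.
$$

\subsection{Virtual K\"ahler metrics}
Consider a finite formal sum
$$
\mathcal K=\sum_jc_j\,[\omega_j,u_j]\,,\qquad c_j\in\mathbb Z,\qquad\sum_jc_j=1\,,
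$$
where the $\omega_j$ are Hermitian metrics on a complex manifold $M$ and the $u_j$ are smooth real functions on $M$. Given $x\in M$, replace each pair by its germ at $x$ and collect equal terms. We call $\mathcal K$ a {\it virtual K\"ahler metric} if, for every $x$, all the germs $[\omega,u]$ which remain satisfy $\omega=\ddb u$. For a fibration, we only require the $\omega_j$ to be admissible. The following result is proved in Section~\ref{S2}.

\begin{theorem}\label{T1.1}
Every complex manifold $M$ has a virtual K\"ahler metric. One can take $c_j=\pm1$, with a number of terms which depends only on $\dim M$.
\end{theorem}

The signs are essential, since a compact manifold of positive dimension has no strictly plurisubharmonic function. For the same reason, an ordinary K\"ahler metric on such a manifold is not an instance of the definition.

\subsection{The Dolbeault complex}
Let $(E,h)$ be a holomorphic Hermitian bundle over a compact Hermitian manifold $(X,\omega)$ with volume form $dx_\omega$. On the diagonal, the supertrace of the heat kernel of $2(\bar\partial+\bar\partial^*)^2$ has an expansion $\sum_\ell t^{(\ell-m)/2}a_\ell(x,\omega,E)$. The coefficients are universal functions of finite jets of $\omega$ and $h$, and $a_m$ is the local index density. The following theorem is due to Patodi~\cite{P}; see also~\cite{G95}.

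\begin{theorem}\label{T1.2}
If $\omega$ is K\"ahler, then $a_\ell(x,\omega,E)=0$ for $\ell<m$, and $a_m(x,\omega,E)dx_\omega$ is the part $\{\Td(g_\omega)\ch(h)\}_m$ of degree $m$ of $\Td(g_\omega)\ch(h)$.
\end{theorem}

This includes the Witten deformation. If $\Theta$ is a $\bar\partial$-closed $(0,1)$-form, then $\bar\partial+\Theta\wedge$ is a holomorphic structure $L_\Theta$ on the trivial Hermitian line bundle, with Chern character form $\exp(-\frac1\pi d\operatorname{Im}\Theta)$. These deformations show how far a single metric can go. The implication from (1) to (2) below is Bismut's theorem~\cite{B89}; we derive the converse in Section~\ref{S3.1}.

\begin{lemma}\label{L1.3}
The following assertions are equivalent.
\begin{enumerate}
\item $\partial\bar\partial\omega=0$.
\item $a_\ell(x,\omega,L_\Theta)=0$ for all $\ell<m$, all $x$, and all $\bar\partial$-closed $(0,1)$-forms $\Theta$.
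\end{enumerate}
\end{lemma}

With a virtual metric there is no restriction, as we show in Section~\ref{S3.2}.

\begin{theorem}\label{T1.4}
Let $\mathcal K$ be a virtual K\"ahler metric on a compact complex manifold $X$. For every $(E,h)$ and at every point $x$:
\begin{enumerate}
\item $\sum_jc_j\,a_\ell(x,\omega_j,E)dx_{\omega_j}=0$ for $\ell<m$.
\item $\sum_jc_j\,a_m(x,\omega_j,E)dx_{\omega_j}=\sum_jc_j\{\Td(g_{\omega_j})\ch(h)\}_m$.
\end{enumerate}
\end{theorem}

\subsection{Analytic torsion forms}
Let $\pi:M\to S$ be a fibration and let $E$ be a holomorphic bundle over $M$. Suppose that the dimensions of the spaces $H^q(X_s,E)$ do not depend on $s$. They then form a graded holomorphic bundle $H=\bigoplus_qH^q$ over $S$, and we put $\ch(H):=\sum_q(-1)^q\ch(H^q)$. Let $g$, $h$, and $k$ be arbitrary Hermitian metrics on $TX$, on $E$, and on the bundles $H^q$.

An admissible form $\omega$ and the metric $h$ determine an $L^2$ metric $k_\omega$ on $H$. They also determine a zeta-regularized form $T(\omega,h)\in P^S$, recalled in Section~\ref{S3.4}, which is the torsion form of~\cite{BK} when $d\omega=0$. Define classes in $\widetilde P^S$ by
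\begin{align}
T_\omega(g,h,k)&:=T(\omega,h)+\wch(k_\omega,k)-\pi_*\{\wTd(g_\omega,g)\ch(h)\}\,,\label{E1.b}\\
\mathcal T(g,h,k)&:=\sum_jc_j\,T_{\omega_j}(g,h,k)\,,\label{E1.c}
\end{align}
where $\mathcal K=\sum_jc_j[\omega_j,u_j]$ is a virtual K\"ahler metric for $\pi$. The next theorem is our main result. It is proved in Section~\ref{S4}.

\begin{theorem}\label{T1.5}
The class $\mathcal T$ has the following properties.
\begin{enumerate}
\item It does not depend on $\mathcal K$, and it commutes with holomorphic base change.
\item $dd^c\mathcal T(g,h,k)=\ch(H,k)-\pi_*\{\Td(g)\ch(h)\}$.
\item For a second choice of metrics, $\mathcal T(g',h',k')-\mathcal T(g,h,k)$ equals
$$
\wch(k,k')-\pi_*\{\wTd(g,g')\ch(h)+\Td(g')\wch(h,h')\}\,.
$$
\item If $\omega$ is admissible and closed, then $\mathcal T(g_\omega,h,k_\omega)$ is the class of the Bismut--K\"ohler form $T(\omega,h)$.
\item For every admissible $\omega$, the difference $\mathcal T(g_\omega,h,k_\omega)-T(\omega,h)$ is local. It is the integral along the fibers of a density whose value at $x$ depends only on finite jets at $x$ of $\omega$, $h$, and the $\omega_j$.
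\end{enumerate}
\end{theorem}

Passing to Bott--Chern cohomology in Assertion~(2) recovers Bismut's theorem $\ch(H)=\pi_*\{\Td(TX)\ch(E)\}$. From~\cite{B13} we use only the preliminary elliptic theory.

\subsection{The Quillen metric}
We now make no assumption on the dimensions of the cohomology. The determinant of the direct image is a holomorphic line bundle $\lambda(E)$ over $S$ with fibers $\bigotimes_q\{\det H^q(X_s,E)\}^{(-1)^q}$. Let $\zeta_q$ be the zeta function of the nonzero spectrum of $(\bar\partial+\bar\partial^*)^2$ in degree $q$. The Quillen metric is
$$
\|\cdot\|^2_{Q,g,h}:=|\cdot|^2_{L^2}\exp\Big\{\sum_q(-1)^{q+1}q\,\zeta_q'(0)\Big\}\,.
$$
It is smooth on $\lambda(E)$ for every fibration and all Hermitian metrics~\cite[Section~3]{BGS3}. Its logarithmic derivative under $h\to e^{\varepsilon f}h$ is $\int_Xf\,a_m\,dx$. Thus the failure of Theorem~\ref{T1.2} for general metrics makes the usual anomaly formula fail as well. We define a new metric by
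\begin{equation}\label{E1.d}
\log\|\cdot\|^2_{g,h}:=\sum_jc_j\Big\{\log\|\cdot\|^2_{Q,g_{\omega_j},h}-\int_X\wTd(g_{\omega_j},g)\ch(h)\Big\}\,.
\end{equation}
This is a metric because $\sum_jc_j=1$. The remaining results are proved in Section~\ref{S5}.

\begin{theorem}\label{T1.6}
Let $\pi$ be any fibration and let $g$ and $h$ be any Hermitian metrics.
\begin{enumerate}
\item The metric $\|\cdot\|_{g,h}$ is smooth. Its value at $s$ depends only on $X_s$ and the restrictions of $g$ and $(E,h)$ to $X_s$. It is the Quillen metric at $s$ if $g$ is K\"ahler on $X_s$.
\item $c_1(\lambda(E),\|\cdot\|_{g,h})$ is the $(1,1)$ part of $\pi_*\{\Td(g)\ch(h)\}$.
\item $\log\|\cdot\|^2_{g',h'}-\log\|\cdot\|^2_{g,h}=-\int_X\{\wTd(g,g')\ch(h)+\Td(g')\wch(h,h')\}$.
\end{enumerate}
\end{theorem}

\subsection{Manifolds with trivial canonical bundle}
Let $X$ be compact and connected, with a nowhere vanishing holomorphic $n$-form $\Omega$. Call a Hermitian metric {\it normalized} if its volume is $1$ and its volume form is a constant multiple of $\Omega\wedge\bar\Omega$. Every conformal class contains exactly one such metric. A normalized metric $g$ induces metrics on the bundles $\L^p:=\Lambda^pT^*X$, and hence, by Equation~(\ref{E1.d}), a metric on
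$$
\lambda_{\mathrm{BCOV}}:=\bigotimes_p\lambda(\Lambda^pT^*X)^{(-1)^pp}\,.
$$
For K\"ahler manifolds, the next result goes back to Bershadsky, Cecotti, Ooguri, and Vafa~\cite{BCOV}; see~\cite{FLY,EFM}. Here it also covers, for example, the non-K\"ahler threefolds produced by conifold transitions.

\begin{theorem}\label{T1.7}\
\begin{enumerate}
\item The metric on $\lambda_{\mathrm{BCOV}}$ does not depend on the normalized metric $g$.
\item Let $\pi$ be a fibration whose fibers are connected and have trivial canonical bundle. Give the line bundle $L$ with fibers $H^0(X_s,K_{X_s})$ its $L^2$ metric. Then the metric on $\lambda_{\mathrm{BCOV}}$ is smooth and, as differential forms,
$$
c_1(\lambda_{\mathrm{BCOV}})=\frac{\chi(X)}{12}\,c_1(L)\,.
$$
\end{enumerate}
\end{theorem}

\section{The construction of virtual K\"ahler metrics}\label{S2}

\subsection{Formal sums and their germs}
By a {\it formal sum} of functions or forms we mean an element of the free abelian group which they generate. Its {\it weight} is the sum of its coefficients. Its {\it germ} at $x$ is its image in the free abelian group on germs at $x$. Suppose that the germ of $\Psi(f_1,\dots,f_r)$ at each point depends only on the germs of the arguments there. We extend $\Psi$ multilinearly to formal sums. Then weights multiply, and the germ of the result can be computed from the germs of the arguments, after collecting terms in each of them.

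A formal sum of admissible forms is {\it locally closed} if its germ at each point is a combination of germs of closed forms. If $\mathcal K$ is a virtual K\"ahler metric, then $\sum_jc_j[\omega_j]$ is locally closed. All our applications rest on the following observation.

\begin{lemma}\label{L2.1}
Let $e$ assign a section $e(\omega)$ of a fixed vector bundle over $M$ to each admissible form $\omega$. Assume that $e(\omega)(x)$ depends only on the germ of $\omega$ at $x$, and vanishes if that germ is closed. If $\sum_jc_j[\omega_j]$ is locally closed, then $\sum_jc_j\,e(\omega_j)=0$.
\end{lemma}

\begin{proof}
At a given point, group the terms according to their germs. A germ which is not closed has total coefficient zero, and a closed germ contributes zero.
\end{proof}

Fix a smooth function $\beta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[\frac54,\infty)$. The next lemma allows pointwise theorems about K\"ahler fibrations to be applied to germs.

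\begin{lemma}\label{L2.2}
Suppose that an admissible form $\omega$ is closed near $x$. Then the germ of $(\pi,\omega,E,h)$ at $x$ also occurs in a fibration with a globally closed admissible form.
\end{lemma}

\begin{proof}
Choose holomorphic coordinates $(z,w)$ centered at $x$ with $\pi(z,w)=w$, and a holomorphic frame for $E$. Write $\omega=\ddb u$ near $x$, and let $u_2$ be the Taylor polynomial of $u$ of degree two. The form
$$
\ddb u_2+\ddb\big\{\beta(|(z,w)|/\varepsilon)\,(u-u_2)\big\}
$$
is closed and agrees with $\omega$ near $x$. It differs from the constant form $\omega(x)$ by $O(\varepsilon)$, and equals it outside the ball of radius $2\varepsilon$. For small $\varepsilon$, it therefore defines a closed admissible form on the fibration $(\mathbb C^n/\mathbb Z^{2n})\times\mathbb C^{\dim S}\to\mathbb C^{\dim S}$. Extend the germ of $h$ to a metric on the trivial bundle.
\end{proof}

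\subsection{A covering lemma}
Fix a complete Hermitian metric $\omega_0$ on $M$.

\begin{lemma}\label{L2.3}
There are constants $r$ and $C$, depending only on $\dim M$, and smooth functions $\chi_a,\kappa_a:M\to[0,1]$ and $\phi_a:M\to\mathbb R$, for $1\le a\le r$, such that:
\begin{enumerate}
\item Every point has a neighborhood on which some $\chi_a$ equals $1$.
\item $\kappa_a=1$ on a neighborhood of $\supp\chi_a$.
\item $\ddb\phi_a\ge\omega_0$ on $\supp\kappa_a$.
\item The form $\theta_a:=\ddb(\chi_a\phi_a)-\chi_a\,\ddb\phi_a$ satisfies $\theta_a\ge-C\omega_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M$ is compact and the constants may depend on $M$, any finite cover by coordinate balls will do. In general we use a Whitney covering. Call $\varrho\in(0,1]$ good at $x$ if the ball $B(x,\varrho)$ carries holomorphic coordinates which distort distances, and lengths of tangent vectors, by a factor of at most $2$. The supremum $\varrho(x)$ of the good radii is positive and $1$-Lipschitz. Set $\delta:=\varrho/1000$.

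Choose a maximal family of points $x_\nu$ for which the balls $B(x_\nu,\delta_\nu/3)$ are disjoint, where $\delta_\nu:=\delta(x_\nu)$. Then the balls $B(x_\nu,\delta_\nu)$ cover $M$. Put $B_\nu:=B(x_\nu,20\delta_\nu)$. If two of these larger balls meet, their radii differ by a factor less than $2$. Counting separated points in a good chart shows that each $B_\nu$ meets fewer than $r$ others, with $r$ depending only on $\dim M$. So the $B_\nu$ form a locally finite family, which can be divided into $r$ subfamilies of pairwise disjoint balls.

On each ball $B_\nu$ of the $a^{\rm th}$ subfamily, take good coordinates $z$ centered at $x_\nu$ and set
$$
\chi_a:=\beta\Big(\frac{|z|}{2\delta_\nu}\Big),\qquad
\kappa_a:=\beta\Big(\frac{|z|}{4\delta_\nu}\Big),\qquad
\phi_a:=4|z|^2\beta\Big(\frac{|z|}{6\delta_\nu}\Big)\,.
$$
Extend these functions by zero. Assertions (1)--(3) are clear. On $\supp\chi_a$, derivatives of order $l\le2$ of $\chi_a$ and of $\phi_a$ are $O(\delta_\nu^{-l})$ and $O(\delta_\nu^{2-l})$, respectively. This gives Assertion~(4).
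\end{proof}

\subsection{The proof of Theorem~\ref{T1.1}}
Patching the potentials $\phi_a$ with the functions $\chi_a$ destroys positivity, because the derivatives of $\chi_a$ are too large. We replace each $\chi_a$ by a signed sum of functions with small derivatives. Dividing a deformation into many small steps is familiar from fragmentation arguments~\cite{Th} and from Gromov's use of microflexibility~\cite{Gr}; here the steps are recombined with signs.

Fix an integer $N\ge\max(2,2rC)$ and define a formal sum of functions from $M$ to $[0,1]$ by
$$
F_a:=\sum_{l=1}^{N}\Big[\frac{l-1+\chi_a}{N}\Big]-\sum_{l=1}^{N-1}\Big[\frac lN\Big]\,.
$$
It has weight $1$. Wherever $\chi_a$ is locally $0$ or locally $1$, the sum telescopes:
\begin{equation}\label{E2.a}
(F_a)_x=[0]\ \text{ if }x\notin\supp\chi_a,\qquad
(F_a)_x=[1]\ \text{ if }\chi_a=1\text{ near }x\,.
\end{equation}
For functions $f=(f_1,\dots,f_r)$, put
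$$
u_f:=\sum_af_a\phi_a,\qquad
\omega_f:=\sum_a\kappa_a\,\ddb(f_a\phi_a)+\prod_a(1-\kappa_af_a)\,\omega_0\,.
$$
Let $\mathcal K$ be the value on $(F_1,\dots,F_r)$ of the multilinear extension of $f\mapsto[\omega_f,u_f]$. It has weight $1$ and consists of $(2N-1)^r$ terms with coefficients $\pm1$.

We first check that every term is a Hermitian metric. If $f_a$ occurs in $F_a$, then $\ddb(f_a\phi_a)-f_a\,\ddb\phi_a$ is either $\theta_a/N$ or $0$. Put $t_a:=\kappa_af_a\in[0,1]$. Lemma~\ref{L2.3} and the inequality $\prod_a(1-t_a)\ge1-\sum_at_a$ give
$$
\omega_f\ge\Big\{\sum_at_a+\prod_a(1-t_a)-\frac{rC}N\Big\}\omega_0\ge\frac12\,\omega_0\,.
$$

We next compute the germ of $\mathcal K$ at $x$, applying Equation~(\ref{E2.a}) to each argument. Consider a term $f$ which remains. For each $a$, either $x\notin\supp\chi_a$ and $f_a=0$ near $x$, or $x\in\supp\chi_a$ and $\kappa_a=1$ near $x$. In both cases, $\kappa_a\,\ddb(f_a\phi_a)=\ddb(f_a\phi_a)$ near $x$. Moreover, some $\chi_a$ equals $1$ near $x$. For that index, $f_a=\kappa_a=1$ near $x$, so the product multiplying $\omega_0$ vanishes there. Hence $\omega_f=\ddb u_f$ near $x$.\qed

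\section{Local invariants of the heat trace}\label{S3}

\subsection{The proof of Lemma~\ref{L1.3}}\label{S3.1}
Assume Assertion~(2). We may suppose $n\ge2$. Take $\Theta=\bar\partial f$ with $f$ real, so that $L_\Theta$ has curvature $F=2\partial\bar\partial f$. Regard $\Lambda^{0,*}$ as the spin$^c$ spinor bundle, and write $c(\cdot)$ for Clifford multiplication by forms. The supertrace vanishes in Clifford degree less than $m$. On $c(\sigma)$, with $\sigma$ an $m$-form, it is a nonzero constant times $\star\sigma$.

By Bismut's Lichnerowicz formula~\cite[Theorems~1.3 and 2.2]{B89},
$$
2(\bar\partial+\bar\partial^*)^2=\nabla^*\nabla-W,\qquad W=-c(F)+b\,c(\partial\bar\partial\omega)+W_0\,.
$$
Here $b$ is a nonzero constant, and $W_0$ has Clifford degree at most $2$ and does not involve $f$. The connection $\nabla$ is the tensor product of the Chern connection of $L_\Theta$ with a spin$^c$ lift of a metric connection which does not involve $f$. So the curvature of $\nabla$ has Clifford degree at most $2$, and covariant differentiation preserves Clifford degree.

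Give weight $2$ to $W$, to the curvature of $\nabla$, and to the Riemann tensor, and weight $1$ to each covariant derivative. Then $a_{m-2}$ is a sum of supertraces of monomials of weight $m-2$ in these objects~\cite{G95}. Consider its part which is homogeneous of degree $n-2$ in $f$. The factors containing $F$ use weight at least $m-4$ and supply Clifford degree at most $m-4$. The remaining weight must supply degree $4$, which only a factor $c(\partial\bar\partial\omega)$ can do. Thus only the monomial $W^{n-1}$ contributes. The case of constant coefficients shows that its coefficient is $(4\pi)^{-n}/(n-1)!$.

The part in question is therefore a nonzero multiple of $\star(F^{n-2}\wedge\partial\bar\partial\omega)$, and it vanishes by assumption. At a given point, $\mathrm iF$ is an arbitrary real $(1,1)$-form, and the powers $F^{n-2}$ span $\Lambda^{n-2,n-2}$. Hence $\partial\bar\partial\omega=0$.\qed

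\subsection{The proof of Theorem~\ref{T1.4}}\label{S3.2}
Let $e(\omega):=a_\ell(x,\omega,E)dx_\omega$ if $\ell<m$, and let $e(\omega):=a_m(x,\omega,E)dx_\omega-\{\Td(g_\omega)\ch(h)\}_m$ if $\ell=m$. By Theorem~\ref{T1.2} and Lemma~\ref{L2.2}, $e(\omega)$ vanishes at $x$ if $\omega$ is closed near $x$. Apply Lemma~\ref{L2.1}.\qed

\subsection{The superconnection of an admissible form}\label{S3.3}
We recall the elliptic theory for families. For closed $\omega$ it is due to Bismut, Gillet, and Soul\'e~\cite{BGS2} and to Bismut and K\"ohler~\cite{BK}, whose normalizations we follow. For general $\omega$ it is in Bismut~\cite[Chapters~3 and 4]{B13}.

Let $\mathcal E\to S$ be the bundle with fibers $\Omega^{0,*}(X_s,E)$, with the $L^2$ metric defined by $g_\omega$ and $h$. The $\omega$-orthogonal complement of the vertical bundle is a horizontal distribution. It identifies forms on $S$ with values in $\mathcal E$ with $(0,*)$-forms on $M$ with values in $\pi^*\Lambda^{*,0}T^*S\otimes E$. The operator $\bar\partial$ of $M$ becomes
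$$
A''=\bar\partial^X+\nabla''+A''_{[2]}\,,
$$
where the three terms have degrees $0$, $1$, and $2$ on $S$, and the last has order zero. Let $A'=\bar\partial^{X*}+\nabla'+A'_{[2]}$ be the adjoint superconnection, so that $\nabla'+\nabla''$ is unitary and $(A')^2=0$.

Let $N_V$ be the vertical number operator. Let $\eta$ be multiplication by $\pm\mathrm i\omega^H$, where $\omega^H$ is the horizontal component of $\omega$. The sign is chosen so that $N_t:=N_V+\eta/t$ is the number operator of~\cite{BGS2}. Put
$$
G_t:=t^{N_V/2}e^{-\eta/2t},\qquad B_t'':=G_tA''G_t^{-1},\qquad B_t':=G_t^{-1}A'G_t,\qquad B_t:=B_t''+B_t'\,.
$$
Let $\varphi$ multiply $(p,p)$-forms on $S$ by $(2\pi\mathrm i)^{-p}$, and set
$$
\alpha_t:=\varphi\Str\{e^{-B_t^2}\},\qquad\gamma_t:=\varphi\Str\{N_te^{-B_t^2}\}\,.
$$
The whole construction commutes with holomorphic base change. A {\it density} will mean a section of $\pi^*\Lambda T^*_{\mathbb C}S\otimes\Lambda^{n,n}T^*X$; this bundle does not depend on $\omega$. A form $\sigma$ on $M$ has a component $\{\sigma\}^{\max}$ of top vertical degree, which is a density with the same integral along the fibers.

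\begin{theorem}\label{T3.1}
Let $\omega$ be admissible. The estimates below hold locally uniformly on $S$, with all derivatives.
\begin{enumerate}
\item The forms $\alpha_t$ and $\gamma_t$ lie in $P^S$, and $t\,\partial_t\alpha_t=-dd^c\gamma_t$.
\item Suppose that the cohomology of the fibers has constant dimension. As $t\to\infty$, the forms $\alpha_t$ and $\gamma_t$ converge, with error $O(t^{-1/2})$, to the closed forms $\alpha_\infty:=\ch(H,k_\omega)$ and $\gamma_\infty:=\sum_q(-1)^qq\ch(H^q,k_\omega)$.
\item As $t\to0$, both forms have asymptotic expansions in integer powers of $t$, with finitely many negative powers. The same holds for the density given by $\varphi$ applied to the pointwise supertrace of the kernel of $e^{-B_t^2}$. Its constant term $a(\omega,h)$ is, at each point, a universal smooth function of finite jets of $\omega$ and $h$.
\item If $d\omega=0$, then $a(\omega,h)=\{\Td(g_\omega)\ch(h)\}^{\max}$ at every point.
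\end{enumerate}
\end{theorem}

These results are known; we indicate why only the last one requires $d\omega=0$. Assertion~(1) is the double transgression formula~\cite[Theorem~2.9]{BGS2}. Its proof uses the grading and the identities
$$
(B_t'')^2=(B_t')^2=0,\qquad2t\,\partial_tB_t''=[N_t,B_t''],\qquad2t\,\partial_tB_t'=-[N_t,B_t']\,,
$$
which here hold by construction. Assertion~(2) is the large time theorem of Berline and Vergne~\cite[Theorem~9.19]{BGV}, which applies to any superconnection adapted to a family of Dirac operators. The limiting connection on $H$ is unitary and compatible with the holomorphic structure, so it is the Chern connection. For Assertion~(3), note that $2B_1^2$ is an operator of Laplace type on each fiber, and that the $(p,p)$ part of $e^{-B_t^2}$ is $t^{-p}$ times that of $e^{-tB_1^2}$. So the usual local heat expansion applies. Finally, if $d\omega=0$, then $B_t$ is the Bismut superconnection~\cite[Section~2]{BGS2}, and Assertion~(4) is the local families index theorem~\cite{B86}, \cite[Theorem~10.23]{BGV}.

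\subsection{The torsion form of a single metric}\label{S3.4}
Suppose that the cohomology of the fibers has constant dimension. Set
$$
\zeta(v):=-\frac1{\Gamma(v)}\int_0^\infty t^{v-1}(\gamma_t-\gamma_\infty)\,dt\,,\qquad T(\omega,h):=\zeta'(0)\,.
$$
The integral over $(0,1]$ is continued meromorphically from large $\operatorname{Re}v$, and the integral over $[1,\infty)$ converges for $\operatorname{Re}v<\frac12$. We measure the failure of the local index theorem by the density
$$
e(\omega,h):=a(\omega,h)-\{\Td(g_\omega)\ch(h)\}^{\max}\,.
$$

\begin{lemma}\label{L3.2}\
\begin{enumerate}
\item $dd^cT_\omega(g,h,k)=\ch(H,k)-\pi_*\{\Td(g)\ch(h)\}-\pi_*e(\omega,h)$.
\item If $\sum_jc_j[\omega_j]$ is locally closed, then $\sum_jc_j\,e(\omega_j,h)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Theorem~\ref{T3.1}~(1) and integrate by parts. The boundary terms at $t=1$ cancel, leaving
$$
dd^c\zeta(v)=\frac1{\Gamma(v)}\int_0^\infty t^v\,\partial_t\alpha_t\,dt
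=-\frac v{\Gamma(v)}\int_0^\infty t^{v-1}(\alpha_t-\alpha_\infty)\,dt\,.
$$
The last integral has at most a simple pole at $v=0$, with residue $\pi_*a(\omega,h)-\alpha_\infty$. Since $v/\Gamma(v)=v^2+O(v^3)$, we obtain
$$
dd^cT(\omega,h)=\ch(H,k_\omega)-\pi_*a(\omega,h)\,.
$$
Applying $dd^c$ to the other two terms of Equation~(\ref{E1.b}) gives Assertion~(1).

By Theorem~\ref{T3.1}~(3,4) and Lemma~\ref{L2.2}, $e(\omega,h)$ vanishes at $x$ if $\omega$ is closed near $x$. Assertion~(2) follows from Lemma~\ref{L2.1}.
\end{proof}

\section{Analytic torsion forms}\label{S4}
We use deformations over $\PP$, as in the theory of Bott--Chern classes~\cite{BGS1}. Fix a smooth function $\mu:\PP\to[0,1]$ with $\mu(0)=0$ and $\mu(\infty)=1$. When $(g,h,k)$ is fixed, we write $T_\omega$ for $T_\omega(g,h,k)$.

\begin{lemma}\label{L4.1}
Let $\Omega$ be an admissible form for $M\times\PP\to S\times\PP$ which restricts to $\omega$ at $z=0$ and to $\omega'$ at $z=\infty$. Then
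$$
T_{\omega'}-T_\omega=-I\big(\pi_*e(\Omega,h)\big)\quad\text{in }\widetilde P^S\,.
$$
\end{lemma}

\begin{proof}
Pull back $g$, $h$, and $k$ to the product. By base change, $T_\Omega$ restricts to $T_\omega$ and $T_{\omega'}$. Apply Equation~(\ref{E1.a}) and Lemma~\ref{L3.2}~(1). The first two terms in that lemma are pulled back from $S$, so $I$ annihilates them.
\end{proof}

\subsection{The proof of Theorem~\ref{T1.5}~(1): Independence of choices}
A virtual K\"ahler metric for $\pi$ exists by Theorem~\ref{T1.1}. Let $\sum_jc_j[\omega_j,u_j]$ and $\sum_lc_l'[\omega_l',u_l']$ be two of them. On $M\times\PP$, set
$$
\Omega_{jl}:=(1-\mu)(\omega_j-\ddb u_j)+\mu(\omega_l'-\ddb u_l')+\ddb\big\{(1-\mu)u_j+\mu u_l'\big\}\,.
$$
The restriction of $\Omega_{jl}$ to $M\times\{z\}$ is $(1-\mu(z))\omega_j+\mu(z)\omega_l'$, so $\Omega_{jl}$ is admissible.

The germ of $\Omega_{jl}$ at $(x,z)$ depends only on the germs of the two pairs at $x$. For the pairs which remain after cancellation at $x$, its first two terms vanish, and it is closed. Thus $\sum_{j,l}c_jc_l'[\Omega_{jl}]$ is locally closed. Both sums have weight $1$, so Lemmas~\ref{L4.1} and \ref{L3.2}~(2) give
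$$
\sum_lc_l'T_{\omega_l'}-\sum_jc_jT_{\omega_j}=\sum_{j,l}c_jc_l'(T_{\omega_l'}-T_{\omega_j})
=-I\Big(\pi_*\sum_{j,l}c_jc_l'\,e(\Omega_{jl},h)\Big)=0\,.
$$

Under a base change $S'\to S$, a virtual K\"ahler metric for $\pi$ pulls back to one for the induced fibration. Each term of Equation~(\ref{E1.c}) commutes with base change, and therefore so does $\mathcal T$.\qed

\subsection{The proof of Theorem~\ref{T1.5}~(2): The transgression formula}
Write Lemma~\ref{L3.2}~(1) for $\omega_j$, multiply by $c_j$, and sum. The first two terms are reproduced because $\sum_jc_j=1$. The third disappears by Lemma~\ref{L3.2}~(2).\qed

\subsection{The proof of Theorem~\ref{T1.5}~(3): The anomaly formula}
Choose metrics $(\tilde g,\tilde h,\tilde k)$ over $S\times\PP$ which interpolate between the two triples. Assertions (1) and (2) and Equation~(\ref{E1.a}) give
$$
\mathcal T(g',h',k')-\mathcal T(g,h,k)=I(\ch(H,\tilde k))-\pi_*I\big(\Td(\tilde g)\ch(\tilde h)\big)\,.
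$$
Apply this twice, first changing only $g$ and then changing only $h$ and $k$.\qed

\subsection{The proof of Theorem~\ref{T1.5}~(4): The K\"ahler case}
Let $\omega$ be closed and admissible. The anomaly formula of Bismut and K\"ohler~\cite[Theorem~3.10]{BK} states that, if $\omega'$ is also closed and admissible, then
$$
T(\omega',h)-T(\omega,h)=\wch(k_\omega,k_{\omega'})-\pi_*\{\wTd(g_\omega,g_{\omega'})\ch(h)\}\quad\text{in }\widetilde P^S\,.
$$
Equivalently, $T_{\omega'}=T_\omega$. In particular, $T_{\varepsilon\omega}=T_\omega$ for $\varepsilon>0$. Define
$$
\Omega_j:=\varepsilon\omega+\mu(\omega_j-\ddb u_j)+\ddb(\mu u_j)\,.
$$
This form restricts to $\varepsilon\omega+\mu(z)\omega_j$ on $M\times\{z\}$, so it is admissible. As before, $\sum_jc_j[\Omega_j]$ is locally closed. Lemmas~\ref{L4.1} and \ref{L3.2}~(2) yield
$$
\sum_jc_j\,T_{\omega_j+\varepsilon\omega}=T_{\varepsilon\omega}=T_\omega\,.
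$$
Now apply Lemma~\ref{L4.1} to the forms $\omega_j+\varepsilon\mu\omega$. It shows that, for every $\varepsilon>0$, the class $T_\omega-\mathcal T$ is represented by
$$
-\sum_jc_j\,I\big(\pi_*e(\omega_j+\varepsilon\mu\omega,h)\big)\,.
$$
This form depends smoothly on $\varepsilon\ge0$ by Theorem~\ref{T3.1}~(3). It vanishes at $\varepsilon=0$, where the densities are pulled back from $M$. Since $\widetilde P^S$ is a quotient by a closed subspace, $\mathcal T=T_\omega$. Finally, $T_\omega(g_\omega,h,k_\omega)=T(\omega,h)$ by definition.\qed

\subsection{The proof of Theorem~\ref{T1.5}~(5): Locality}
Apply Lemma~\ref{L4.1} to the forms $(1-\mu)\omega+\mu\omega_j$ and sum over $j$. This gives
$$
\mathcal T(g_\omega,h,k_\omega)-T(\omega,h)=-\pi_*\sum_jc_j\,I\Big(e\big((1-\mu)\omega+\mu\omega_j,h\big)\Big)\,.
$$
The density on the right has the stated dependence by Theorem~\ref{T3.1}~(3).\qed

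\section{The determinant of the cohomology}\label{S5}

\subsection{The proof of Theorem~\ref{T1.6}}
Each term of Equation~(\ref{E1.d}) is smooth, so the metric is smooth.

Suppose first that the cohomology has constant dimension. Let $|\cdot|_k$ be the metric induced by $k$ on $\lambda(E)$, and denote parts of degree zero by a superscript $(0)$. The definitions give
$$
T(\omega,h)^{(0)}=\sum_q(-1)^{q+1}q\,\zeta_q'(0),\qquad
\wch(k_\omega,k)^{(0)}=\log|\cdot|^2_{k_\omega}-\log|\cdot|_k^2\,.
$$
Comparing Equations (\ref{E1.b}), (\ref{E1.c}), and (\ref{E1.d}), we find
\begin{equation}\label{E5.a}
\log\|\cdot\|^2_{g,h}=\log|\cdot|_k^2+\mathcal T(g,h,k)^{(0)}\,.
\end{equation}

For a general fibration, restrict $\mathcal K$ to a single fiber and use Equation~(\ref{E5.a}) with a point as base. Assertion~(1) then follows from Theorem~\ref{T1.5}~(1,4), and Assertion~(3) follows from Theorem~\ref{T1.5}~(3).

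By upper semicontinuity, the dimensions of the cohomology are locally constant on a dense open subset of $S$. On that subset, Equation~(\ref{E5.a}) and Theorem~\ref{T1.5}~(2) give
$$
c_1(\lambda(E),\|\cdot\|_{g,h})=\ch(H,k)^{(1,1)}-dd^c\mathcal T^{(0)}=\big(\pi_*\{\Td(g)\ch(h)\}\big)^{(1,1)}\,.
$$
The first and last expressions are smooth on all of $S$, so they agree everywhere.\qed

\subsection{The proof of Theorem~\ref{T1.7}}
We use the computation of~\cite{BCOV}. In terms of the Chern roots $x_1,\dots,x_n$ of $TX$,
\begin{align*}
\Td(TX)\sum_p(-1)^pp\,\ch(\Lambda^pT^*X)&=-\sum_j\frac{x_j}{e^{x_j}-1}\prod_{l\ne j}x_l\\
&=-c_{n-1}+\frac n2c_n-\frac1{12}c_1c_n+\cdots\,.
\end{align*}
This is an identity of invariant polynomials, so it holds for Chern forms.

Consider a fibration as in Assertion~(2). By Grauert's theorem, $L$ is a holomorphic line bundle, and evaluation identifies $\pi^*L$ with $\Lambda^nT^*X$. Choose a smooth metric $g$ on $TX$ which is normalized on every fiber. The pointwise norm $|\Omega|_g^2$ is then constant on each fiber and equals a fixed multiple of $\int_X|\Omega\wedge\bar\Omega|$. Thus $c_1(g)=-\pi^*c_1(L)$. By Theorem~\ref{T1.6}, the metric induced on $\lambda_{\mathrm{BCOV}}$ is smooth and
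\begin{equation}\label{E5.b}
c_1(\lambda_{\mathrm{BCOV}})=-\frac1{12}\pi_*\{c_1(g)c_n(g)\}=\frac{\chi(X)}{12}\,c_1(L)\,.
\end{equation}

Now let $g$ and $g'$ be normalized metrics on one manifold $X$. On the trivial fibration $X\times\PP\to\PP$, normalize $(1-\mu)g+\mu g'$ on each fiber by a conformal factor. Here $c_1(L)=0$. By Equation~(\ref{E5.b}), the logarithm of the norm of a nonzero constant section of $\lambda_{\mathrm{BCOV}}$ is harmonic on $\PP$, and hence constant. Comparing $z=0$ with $z=\infty$ proves Assertion~(1). Assertion~(2) is then Equation~(\ref{E5.b}).\qed

\begin{thebibliography}{99}
\bibitem{AG} J. \'Alvarez L\'opez and P. Gilkey, The local index density of the perturbed de Rham complex, Czechoslovak Math. J. {\bf71} (2021), 901--932.
\bibitem{AG2} J. \'Alvarez L\'opez and P. Gilkey, The Witten deformation of the Dolbeault complex, J. Geom. {\bf112} (2021), Paper No.~25.
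\bibitem{BGV} N. Berline, E. Getzler, and M. Vergne, {\it Heat kernels and Dirac operators}, Springer, 1992.
\bibitem{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, and C. Vafa, Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes, Comm. Math. Phys. {\bf165} (1994), 311--427.
\bibitem{B86} J.-M. Bismut, The Atiyah--Singer index theorem for families of Dirac operators: two heat equation proofs, Invent. Math. {\bf83} (1986), 91--151.
\bibitem{B89} J.-M. Bismut, A local index theorem for non K\"ahler manifolds, Math. Ann. {\bf284} (1989), 681--699.
\bibitem{B13} J.-M. Bismut, {\it Hypoelliptic Laplacian and Bott--Chern cohomology}, Progress in Mathematics {\bf305}, Birkh\"auser, 2013.
\bibitem{BGS1} J.-M. Bismut, H. Gillet, and C. Soul\'e, Analytic torsion and holomorphic determinant bundles I, Comm. Math. Phys. {\bf115} (1988), 49--78.
\bibitem{BGS2} J.-M. Bismut, H. Gillet, and C. Soul\'e, Analytic torsion and holomorphic determinant bundles II, Comm. Math. Phys. {\bf115} (1988), 79--126.
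\bibitem{BGS3} J.-M. Bismut, H. Gillet, and C. Soul\'e, Analytic torsion and holomorphic determinant bundles III, Comm. Math. Phys. {\bf115} (1988), 301--351.
\bibitem{BK} J.-M. Bismut and K. K\"ohler, Higher analytic torsion forms for direct images and anomaly formulas, J. Algebraic Geom. {\bf1} (1992), 647--684.
\bibitem{BL} J.-M. Bismut and G. Lebeau, Complex immersions and Quillen metrics, Publ. Math. IH\'ES {\bf74} (1991), 1--298.
\bibitem{BSW} J.-M. Bismut, S. Shen, and Z. Wei, {\it Coherent sheaves, superconnections, and Riemann--Roch--Grothendieck}, Progress in Mathematics {\bf347}, Birkh\"auser, 2023.
\bibitem{BFL} J. I. Burgos Gil, G. Freixas i Montplet, and R. Li\c tcanu, Generalized holomorphic analytic torsion, J. Eur. Math. Soc. {\bf16} (2014), 463--535.
\bibitem{EFM} D. Eriksson, G. Freixas i Montplet, and C. Mourougane, BCOV invariants of Calabi--Yau manifolds and degenerations of Hodge structures, Duke Math. J. {\bf170} (2021), 379--454.
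\bibitem{FLY} H. Fang, Z. Lu, and K.-I. Yoshikawa, Analytic torsion for Calabi--Yau threefolds, J. Differential Geom. {\bf80} (2008), 175--259.
\bibitem{G95} P. Gilkey, {\it Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.
\bibitem{GNP} P. Gilkey, S. Nik\v cevi\'c, and J. Pohjanpelto, The local index formula for a Hermitian manifold, Pacific J. Math. {\bf180} (1997), 51--56.
\bibitem{Gr} M. Gromov, {\it Partial differential relations}, Springer, 1986.
\bibitem{P} V. K. Patodi, An analytic proof of Riemann--Roch--Hirzebruch theorem for Kaehler manifolds, J. Differential Geom. {\bf5} (1971), 251--283.
\bibitem{Q} D. Quillen, Determinants of Cauchy--Riemann operators over a Riemann surface, Funct. Anal. Appl. {\bf19} (1985), 31--34.
\bibitem{RS} D. B. Ray and I. M. Singer, Analytic torsion for complex manifolds, Ann. of Math. {\bf98} (1973), 154--177.
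\bibitem{Th} W. Thurston, Foliations and groups of diffeomorphisms, Bull. Amer. Math. Soc. {\bf80} (1974), 304--307.
\end{thebibliography}
\end{document}
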